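\documentclass[11pt, letterpaper]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}

\title[The Hasselmann equation at critical decay]{Critical Well-posedness and Dense Blow-up for the Hasselmann Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Hasselmann equation is the kinetic equation of deep water gravity waves. We show that it is locally well posed at the decay rate dictated by scaling, with no smoothness assumption: every tail $|k|^{-\gamma}$ with $\gamma>19/4$ is allowed. We then prove, without any symmetry assumption, that the data which blow up in finite time are dense in the critical space. Both results come from the diffusion that long waves exert on short waves.
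\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The kinetic equation derived by Hasselmann~\cite{Has} describes the exchange of energy between ocean waves, and it is solved every day in wave forecasting. Its Cauchy problem was treated only recently, and only for spectra which decay much faster than scaling requires.

We address two questions. Is the equation well posed at the decay rate given by its scaling? And do the solutions at that level exist for all time?

\subsection{Gravity waves and their kinetic equation}

The wave action spectrum $n(t,k)\geq 0$, $k\in\R^2$, solves
\begin{equation}\label{HE}\tag{HE}
\partial_t n=\cC(n),\qquad n(0)=n^{\ini},
\end{equation}
where
\begin{equation}\label{defC}
\begin{split}
\cC(n)(k)&=\frac12\int \cT^2\,(n_1n_2n_3+n_0n_2n_3-n_0n_1n_2-n_0n_1n_3)\\
&\qquad\qquad\delta(k_0+k_1-k_2-k_3)\,\delta(\omega_0+\omega_1-\omega_2-\omega_3)\,dk_1\,dk_2\,dk_3 .
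\end{split}
\end{equation}
Here $k_0=k$, $n_j=n(k_j)$, and $\omega_j=\omega(k_j)=|k_j|^{1/2}$. Let $c_{ij}$ be the cosine of the angle between $k_i$ and $k_j$. Up to a constant, which we absorb in the unit of time, the interaction coefficient~\cite[Appendix B]{PRZ} can be written on the resonant set as
\begin{equation}\label{defT}
\cT=-\tfrac12(\omega_0\omega_1\omega_2\omega_3)^{3/2}B,\qquad B=-12+B^+_{01,23}+B^-_{02,13}+B^-_{03,12},
\end{equation}
with
\begin{equation}\label{defB}
\begin{split}
B^\pm_{ij,lm}&=(1\pm c_{ij})(1\pm c_{lm})\pm2(\omega_i\pm\omega_j)^2\left[\frac{1\mp c_{ij}}{\omega_l\omega_m}+\frac{1\mp c_{lm}}{\omega_i\omega_j}\right]\\
&\qquad+\frac{4(\omega_i\pm\omega_j)^2(1\mp c_{ij})(1\mp c_{lm})}{|k_i\pm k_j|-(\omega_i\pm\omega_j)^2}.
\end{split}
\end{equation}
All our results concern this exact coefficient.

\subsection{Physics of gravity wave turbulence}

Zakharov and Filonenko~\cite{ZF} found the stationary spectrum $|k|^{-4}$, which carries energy to small scales. Its tail has finite energy, so the cascade is expected to reach infinite frequency in finite time. This has been studied on differential approximations of \eqref{HE}, see~\cite{CNP}.

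The interaction between long and short waves was analyzed by Zakharov~\cite{Zak} and by Geogjaev and Zakharov~\cite{GZ}. They found a cancellation in $\cT$, and showed that the collision integral converges on $|k|^{-\gamma}$ for $5/2<\gamma<19/4$. In this regime, long waves act on short waves formally as a diffusion in $k$, see~\cite{Zak,KNPS}.

\subsection{Mathematical work on the Cauchy problem}

For the kinetic equation of the cubic Schr\"odinger equation in dimension three, local well-posedness in almost critical spaces is due to Germain, Ionescu and Tran~\cite{GIT}, see also~\cite{AL2}. Thresholds for model kernels which grow at infinity were obtained in~\cite{AL1,Zhu}. Escobedo and Vel\'azquez~\cite{EV} proved blow-up for isotropic solutions of the Schr\"odinger model.

Germain, La and Zhang~\cite{GLZ} studied the one-dimensional MMT model, whose kernel is too singular for gain and loss terms to be estimated separately. They symmetrized the singular part, found that it has a sign, and obtained a nearly scale invariant theory together with a gain of regularity.

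For \eqref{HE}, Pan and Wu~\cite{PW} proved that $\cT^2$ grows quadratically in the largest wave number. They split the collision operator into a dissipative and a bounded part, and constructed local solutions when $\langle k\rangle^{32}n^{\ini}\in L^2$ and $\langle k\rangle^{20}n^{\ini}\in L^\infty$. The best result known to us is that of Deng, Ionescu and Pusateri~\cite{DIP}. They prove existence, uniqueness and continuous dependence in a space with four derivatives, which requires $\langle k\rangle^{30}n^{\ini}\in L^2$. Their Lipschitz estimate holds in a norm with two fewer weights.

\subsection{Main results and outline}

Section~\ref{sec:first} collects formal properties of the equation. In particular, scaling singles out the decay $|k|^{-19/4}$. In Section~\ref{sec:collision}, we define the collision integral rigorously and expand $\cT$.

\medskip

Section~\ref{sec:bilinear} estimates the collision operator in the following spaces. Fix $2<p<\infty$. For $\lambda\in2^{\mathbb Z}$, let $A_\lambda=\{\lambda/17\leq|k|\leq2\lambda\}$, and set
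\[
a_\lambda(f)=\lambda^{\frac{19}4-\frac2p}\|f\|_{L^p(A_\lambda)},\qquad \|f\|_X^2=\sum_\lambda a_\lambda(f)^2,\qquad \|f\|_H=\big\||k|^{\frac{15}4}f\big\|_{L^2}.
\]
Both norms are scale invariant, and $X\subset H$. To keep the wave action finite near $k=0$, we work in
\[
Y=X\cap L^2,\qquad Y_+=\{f\in Y:\ f\geq0\}.
\]
We shall see that each term of \eqref{defC} is in $L^1$ if $n\in Y$. A \emph{solution} on $[0,T]$ is a function $n\in L^\infty(0,T;Y_+)$ such that $n(t)=n^{\ini}+\int_0^t\cC(n)\,ds$ in $L^1$.

The first theorem is proved in Section~\ref{sec:lwp}. We write $\|f\|_{L^r_s}=\|\langle k\rangle^sf\|_{L^r}$.

\begin{theorem}\label{thm:lwp}
Let $n^{\ini}\in Y_+$.
\begin{itemize}
\item[(i)] Equation \eqref{HE} has a unique solution on a maximal interval $[0,T^*)$. It is continuous with values in $Y$, and it conserves wave action, momentum and energy.
\item[(ii)] The lifespan satisfies $T^*\gtrsim\|n^{\ini}\|_X^{-2}$. If it is finite, then $\|n(t)\|_X\gtrsim(T^*-t)^{-1/2}$.
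\item[(iii)] Let $T<T^*$. All data in a neighborhood of $n^{\ini}$ in $Y_+$ have lifespan larger than $T$, and the solution map is continuous from this neighborhood to $C([0,T];Y)$. The same holds with $Y\cap L^r_s$ in place of $Y$, for $1<r<\infty$ and $s\geq0$. If $n^{\ini}\neq0$, the map is moreover Lipschitz for the norm of $H$.
\item[(iv)] For $T<T^*$,
\begin{equation}\label{gain}
\int_0^T\big[|k|^{\frac{19}4}n(t)\big]^2dt<\infty,\qquad\text{where}\quad[F]^2=\iint_{|k-k'|\leq1}|F(k)-F(k')|^2\,dk\,dk'.
\end{equation}
\end{itemize}
\end{theorem}

For instance, every measurable datum with $0\leq n^{\ini}\lesssim\langle k\rangle^{-\gamma}$, $\gamma>19/4$, is allowed. The space $Y$ contains the spaces of~\cite{PW} and~\cite{DIP}.

The proof rests on the idea of~\cite{GLZ}: the singular part of the collision operator is a Dirichlet form whose coefficients are given by the solution, and this form regularizes. In~\cite{GLZ} the gain comes out of the a priori estimate. Here we need it for existence and uniqueness, since at critical decay there are no spare weights to lose when two solutions are compared. We prove that \emph{every} nonzero spectrum gives a coercive form, even without a pointwise lower bound. Estimate \eqref{gain} then recovers one weight on the solution and one on the difference of two solutions.

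\medskip

In Section~\ref{sec:blowup}, the same diffusion is used to produce singularities.

\begin{theorem}\label{thm:blowup}
Let $n^{\ini}\in Y_+\setminus\{0\}$, $T>0$ and $0<\delta\leq1$. There is a radial function $z\in C^\infty(\R^2)$ such that
\[
0\leq z\leq\delta|k|^{-\frac{19}4}\mathbf 1_{|k|\geq1/\delta},\qquad\|z\|_X\leq CT^{-\frac12},\qquad T^*(n^{\ini}+z)\leq T.
\]
The constant $C$ depends only on $p$.
\end{theorem}

No symmetry is imposed on $n^{\ini}$. By Theorem~\ref{thm:lwp}(ii), the size $T^{-1/2}$ is optimal.

\begin{corollary}\label{cor:main}
The data which blow up in finite time are dense in $Y_+$. Moreover, for $s\geq0$:
\begin{itemize}
\item[(i)] if $s+\frac2p>\frac{19}4$, then \eqref{HE} is locally well posed for nonnegative data in $L^p_s$, and $T^*\gtrsim\|n^{\ini}\|_{L^p_s}^{-2}$;
\item[(ii)] if $s+\frac2p\leq\frac{19}4$, then for every $T>0$ the smooth data in $Y_+$ with $T^*\leq T$ are dense among the nonnegative functions of $L^p_s$.
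\end{itemize}
\end{corollary}

The perturbation $z$ is a sum of small packets at widely separated scales, each of which is amplified by all the longer waves. Related strategies are known for the Euler equation: the accumulation of strain over many scales in~\cite{BL}, and the infinite cascades of~\cite{CMZ}.

\subsection{Perspectives}

\noindent\underline{Rapidly decaying data.} The data built in Theorem~\ref{thm:blowup} have a critical tail. We do not prove blow-up for Schwartz data. This would require an understanding of the interactions between comparable scales, which our construction keeps perturbative.

\step{Beyond the critical space.} Corollary~\ref{cor:main}(ii) is a statement about the lifespan in $Y$. It does not exclude weaker solutions with heavier tails, such as $|k|^{-4}$, and constructing them remains open. We also leave open the endpoint $p=2$, at which the proof of Lemma~\ref{lem:bilinear} diverges logarithmically.

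\subsection{Notations}

Implicit constants may depend on $p$ and on the exponents in the statement at hand. The letters $\lambda,\kappa,\Lambda$ denote dyadic numbers. We write $\hat k=k/|k|$, $x\wedge y=\det(x,y)$, $\|\cdot\|_r$ for the $L^r$ norm, and $f_j=f(k_j)$.

\section{First properties of the Hasselmann equation}\label{sec:first}

The computations of this section are formal.

\subsection{Conserved quantities}

On the resonant set, $\cT$ is invariant under the exchanges $0\leftrightarrow1$, $2\leftrightarrow3$ and $(0,1)\leftrightarrow(2,3)$. In $\int\psi\,\cC(n)\,dk$, one can therefore replace $\psi_0$ by $\frac14(\psi_0+\psi_1-\psi_2-\psi_3)$. This gives the conservation of wave action, momentum and energy,
\[
\int n\,dk,\qquad\int k\,n\,dk,\qquad\int\omega\,n\,dk .
\]

\subsection{Scaling}

Since $\cT$ is homogeneous of degree $3$, the operator $\cC$ commutes with
\[
R_\Lambda f(k)=\Lambda^{-\frac{19}4}f(k/\Lambda).
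\]
Thus $R_\Lambda$ maps solutions to solutions without changing the time variable. It is an isometry of $X$ and of $H$. The other scaling, $n\mapsto An(A^2t)$, explains the power in Theorem~\ref{thm:lwp}(ii).

\subsection{A heuristic for blow-up}

Consider many small packets at separated scales. Label each by the squared $X$ norm $y$ of the initial packets lying below it, and let $\tau(t,y)$ be the amount of diffusion it has undergone at time $t$. Diffusion moves a packet to higher frequencies, so its squared critical norm should grow like $e^{c\tau}$. Each packet in turn diffuses all those above it. This suggests the Liouville equation $\partial_t\partial_y\tau=ce^{c\tau}$, whose solution blows up when $ty$ reaches a fixed constant.

\section{The collision operator}\label{sec:collision}

\subsection{The resonant measure}

Let $\Omega=\omega_0+\omega_1-\omega_2-\omega_3$ and $v=\nabla\omega$. The inverse of $k\mapsto v(k)$ is $v\mapsto v/(4|v|^3)$, so that
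\begin{equation}\label{velocity}
|v(x)-v(y)|\gtrsim R^{-3/2}|x-y|\qquad\text{if }0<|x|,|y|\leq R.
\end{equation}

Fix $k_0=k$. Any two of $k_1,k_2,k_3$ are coordinates on $\{k_0+k_1=k_2+k_3\}$, and all choices give the same Lebesgue measure. If $\{i,j,l\}=\{1,2,3\}$, the gradient of $\Omega$ in $k_j$ at fixed $k_i$ has length $|v_j-v_l|$. Hence the only critical point of $\Omega$ is $k_1=k_2=k_3=k$, and the coarea formula defines the measure $d\sigma_k=\delta(\Omega)\,dk_2\,dk_3$. This measure does not charge two-dimensional planes, such as the trivial resonances. We have
\begin{equation}\label{coarea}
\int F\,d\sigma_k=\int_{\R^2}\int_{\mathscr C_i}F\,\frac{d\ell}{|v_j-v_l|}\,dk_i,
\end{equation}
where $\mathscr C_i$ is the curve described by $k_j$, or isometrically by $k_l$, when $k_0$ and $k_i$ are fixed.

For almost every $k_i$, this curve has an equation $|x|^{1/2}\pm|x-P|^{1/2}=E$ with $P\neq0$. The product of $\zeta|x|^{1/2}+\zeta'|x-P|^{1/2}-E$ over all fourth roots of unity $\zeta,\zeta'$ is a nonzero real polynomial in $x$ of degree at most $8$. By Crofton's formula, the length of $\mathscr C_i$ in any disc $D$ of radius $r$ is $O(r)$. A dyadic decomposition around $x_0$ then gives
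\begin{equation}\label{crofton}
\int_{\mathscr C_i\cap D}|x-x_0|^{-\theta}\,d\ell(x)\lesssim r^{1-\theta},\qquad0\leq\theta<1,\quad x_0\in\R^2 .
\end{equation}

\subsection{Pairing the wave vectors}

Let $\cR$ be the set of resonant quartets such that
\[
(|k_0|-|k_1|)(|k_2|-|k_3|)>0.
\]
We call $k_0,k_2$ \emph{partners}, and likewise $k_1,k_3$.

\begin{lemma}\label{lem:partners}
On $\cR$, the lengths of two partners differ by a factor of at most $16$.
\end{lemma}

\begin{proof}
By symmetry, assume that $\omega_0<\omega_1$ and $\omega_2<\omega_3$. Then $\omega_3\leq\omega_0+\omega_1\leq2\omega_1$. Since $|k_1|\leq|k_0|+|k_2|+|k_3|$,
\[
\omega_2+\omega_3-\omega_0=\omega_1\leq\omega_0+(\omega_2^2+\omega_3^2)^{1/2}\leq\omega_0+\omega_3+\tfrac12\omega_2 .
\]
Thus $\omega_2\leq4\omega_0$. Exchanging $(0,1)$ and $(2,3)$ gives the reverse bounds.
\end{proof}

We split $\cR$ into the sets
\[
\cR_{\lambda,\kappa}=\cR\cap\{\lambda\leq|k_0|+|k_2|<2\lambda,\ \ \kappa\leq|k_1|+|k_3|<2\kappa\},
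\]
and always write $m=\min(\lambda,\kappa)$ and $M=\max(\lambda,\kappa)$. On $\cR_{\lambda,\kappa}$,
\[
k_0,k_2\in A_\lambda,\qquad k_1,k_3\in A_\kappa,\qquad|k_2-k_0|=|k_1-k_3|\leq2m.
\]
We say that $\lambda$ and $\kappa$ are \emph{separated} if $M\geq2^7m$. In that case,
\begin{equation}\label{separated}
|x-y|\sim M\quad\text{and}\quad|v(x)-v(y)|\sim m^{-1/2}\qquad\text{for }x\in A_\lambda,\ y\in A_\kappa .
\end{equation}

\subsection{The interaction coefficient}

The upper bound in the next lemma is due to Pan and Wu~\cite{PW}, and the leading term was found in~\cite{Zak,GZ}. We need the expansion with a uniform remainder, so we give a proof.

\begin{lemma}\label{lem:kernel}
On $\cR_{\lambda,\kappa}$, we have $|\cT|\lesssim m^2M$. If $\kappa\leq\lambda$, then
\begin{equation}\label{expansion}
\cT=|k_1|^2(1+c_{13})\,k_0\cdot(\hat k_1+\hat k_3)+O(\kappa^{5/2}\lambda^{1/2}).
\end{equation}
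\end{lemma}

\begin{proof}
The denominators in \eqref{defB} satisfy
\[
(\omega_i+\omega_j)^2-|k_i+k_j|\geq2\omega_i\omega_j,\qquad|k_i-k_j|-(\omega_i-\omega_j)^2\geq2|\omega_i-\omega_j|\min(\omega_i,\omega_j).
\]
So $B$ is bounded when $M/m$ is bounded. By symmetry, it remains to prove \eqref{expansion} for $\lambda/\kappa$ large.

\step{Coordinates.} After a dilation and a rotation, we may assume that
\begin{gather*}
\omega_0=\tfrac1\epsilon-\tfrac d2,\qquad\omega_2=\tfrac1\epsilon+\tfrac d2,\qquad\omega_1=1+\tfrac d2,\qquad\omega_3=1-\tfrac d2,\\
\hat k_0=(\cos\phi,-\sin\phi),\qquad\hat k_2=(\cos\phi,\sin\phi),\qquad\hat k_1=(x,y),\qquad\hat k_3=(x',y'),
\end{gather*}
with $\epsilon$ small and $|\phi|\leq\pi/2$. Put $x_\pm=x\pm x'$ and $s_\pm=\epsilon^{-1}\pm1$. The two components of $k_2-k_0=k_1-k_3$ read
\[
\tfrac{2d}\epsilon\cos\phi=\big(1+\tfrac{d^2}4\big)x_-+dx_+,\qquad(\omega_0^2+\omega_2^2)\sin\phi=y-y'+O(d).
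\]
Therefore
\[
d=\tfrac\epsilon2x_-+\tfrac{\epsilon^2}4x_+x_-+O(\epsilon^3),\qquad\phi=\tfrac{\epsilon^2}2(y-y')+O(\epsilon^3),
\]
and, up to $O(\epsilon^4)$,
\[
c_{01}=x-\phi y,\qquad c_{12}=x+\phi y,\qquad c_{03}=x'-\phi y',\qquad c_{23}=x'+\phi y'.
\]
Below, $\equiv$ means equality up to $O(\epsilon^2)$. The bound on the denominators shows that $B^-_{02,13}\equiv0$. We compute $B^+_{01,23}+B^-_{03,12}$ term by term. The first terms of \eqref{defB} add up to $2+2xx'+O(\epsilon^2)$.

\step{The second terms.} Let $Z=\epsilon^{-1}+\epsilon(1+x_-^2/16)$. Since $s_+=\omega_0+\omega_1=\omega_2+\omega_3$ and $s_-=\omega_0-\omega_3=\omega_2-\omega_1$, partial fractions give
\begin{align*}
\frac{s_+^2}{\omega_2\omega_3}&\equiv Z+2+\frac{s_+d}2,&\frac{s_+^2}{\omega_0\omega_1}&\equiv Z+2-\frac{s_+d}2,\\
\frac{s_-^2}{\omega_0\omega_3}&\equiv Z-2+\frac{s_-d}2,&\frac{s_-^2}{\omega_1\omega_2}&\equiv Z-2-\frac{s_-d}2 .
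\end{align*}
Up to $O(\epsilon^2)$, the second terms therefore add up to
\[
-4Zx_++16-\frac{2dx_-}\epsilon\equiv-\frac{4x_+}\epsilon+16-x_-^2-\epsilon x_+\Big(4+\frac34x_-^2\Big).
\]

\step{The third terms.} Let $\beta=x_+/2+\epsilon x_-^2/4$. Averaging the expansions of $|k_0+k_1|$ and $|k_2+k_3|$, which are equal, gives $|k_0+k_1|\equiv\epsilon^{-2}+\beta$. In the same way $|k_0-k_3|\equiv\epsilon^{-2}-\beta$. The third terms thus add up to $F_-P_--F_+P_+$, where
\[
F_\pm\equiv\frac{4s_\pm^2}{2/\epsilon\pm1-\beta}\equiv\frac2\epsilon\pm3+\beta+\frac\epsilon2(1\pm\beta)^2,
\]
$P_+=(1-c_{01})(1-c_{23})$ and $P_-=(1+c_{03})(1+c_{12})$. Using $(y-y')(xy'-x'y)=x_+(c_{13}-1)$, we find
\[
\frac{P_-+P_+}2\equiv1+xx',\qquad\frac{P_--P_+}2=x_++\frac{\epsilon^2}2x_+(1-c_{13})+O(\epsilon^3).
\]
Since $x_+^2-x_-^2=4xx'$, this gives
\[
F_-P_--F_+P_+\equiv\frac{4x_+}\epsilon-6-6xx'+x_+^2+\epsilon x_+\Big(\frac34x_-^2+2-2c_{13}\Big).
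\]

\step{Conclusion.} In the sum, the orders $\epsilon^{-1}$ and $1$ cancel, and $B\equiv-2\epsilon x_+(1+c_{13})$. Hence $\cT=\epsilon^{-2}x_+(1+c_{13})+O(\epsilon^{-1})$, which is \eqref{expansion}.
\end{proof}

\subsection{A symmetric representation}

Let $d\mu_k=\mathbf 1_{\cR}\cT^2\,d\sigma_k$ and $d\mu=d\mu_k\,dk$. The measure $\mu$ is invariant under the relabelings
\begin{equation}\label{klein}
(0,1,2,3)\mapsto(2,3,0,1),\quad(1,0,3,2),\quad(3,2,1,0),
\end{equation}
which all preserve partners. The exchange $2\leftrightarrow3$ maps $\cR$ to its complement, up to a null set. Therefore $\cC(n)=\cQ_nn$, where
\begin{equation}\label{defQ}
\begin{gathered}
\cQ_fg=\cL_fg+\cV_fg,\\
\cL_fg(k)=\int f_1f_3\,(g_2-g_0)\,d\mu_k,\qquad\cV_f(k)=\int f_2\,(f_3-f_1)\,d\mu_k .
\end{gathered}
\end{equation}
This is a variant of the splitting of~\cite{PW}. The operator $\cV_f$ acts by multiplication. By \eqref{coarea} with $i=2$,
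\[
\cL_fg(k)=\int J_f(k,\xi)\big(g(k+\xi)-g(k)\big)\,d\xi,
\]
where
\[
J_f(k,\xi)=\int\mathbf 1_{\cR}\cT^2f(q)f(q-\xi)\,\delta\big(\omega(q)-\omega(q-\xi)+\omega(k)-\omega(k+\xi)\big)\,dq .
\]
This kernel is \emph{symmetric}, by which we mean that $J_f(k+\xi,-\xi)=J_f(k,\xi)$. Whenever the integrals converge absolutely,
\begin{equation}\label{dirichlet}
\int\psi\,\cL_fg\,dk=-\frac12\int f_1f_3\,(g_2-g_0)(\psi_2-\psi_0)\,d\mu .
\end{equation}

\section{The collision operator in scale invariant spaces}\label{sec:bilinear}

\subsection{Bounds on the collision frequencies}

Let $\eta=1-2/p$, and define
\[
b_\lambda(f)=\lambda^{\frac{15}4}\|f\|_{L^2(A_\lambda)},\qquad\fb_\lambda(f;k)^2=\lambda^{\frac{15}2}\int_{A_\lambda}f(x)^2\Big(1+\frac\lambda{|x-k|}\Big)^\eta dx .
\]
By H\"older's inequality and \eqref{separated},
\begin{equation}\label{bb}
\begin{gathered}
b_\lambda(f)\leq\fb_\lambda(f;k)\lesssim a_\lambda(f),\\
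\fb_\kappa(f;k)\lesssim b_\kappa(f)\quad\text{if $k\in A_\lambda$ and $\lambda,\kappa$ are separated.}
\end{gathered}
\end{equation}
Moreover, for all $\lambda$ and $\kappa$,
\begin{equation}\label{bbaverage}
\lambda^{\frac{15}2}\int_{A_\lambda}g(k)^2\,\fb_\kappa(f;k)^2\,dk\lesssim a_\lambda(g)^2\,b_\kappa(f)^2 .
\end{equation}
For separated scales this follows from \eqref{bb}. Otherwise, integrate in $k$ first and apply the first line of \eqref{bb} to $g$.

\begin{lemma}\label{lem:bilinear}
For every $k$, and for $j=1,3$,
\begin{align}
\int_{\cR_{\lambda,\kappa}}|f_1g_3|\,d\mu_k&\lesssim\Big(\frac\lambda\kappa\Big)^2\,\fb_\kappa(f;k)\,\fb_\kappa(g;k),\label{bil13}\\
\int_{\cR_{\lambda,\kappa}}|f_2g_j|\,d\mu_k&\lesssim\Big(\frac mM\Big)^{1/2}\,\fb_\lambda(f;k)\,\fb_\kappa(g;k).\label{bil2}
\end{align}
\end{lemma}

\begin{proof}
All integrals are restricted to $\cR_{\lambda,\kappa}$. Let $\lambda_2=\lambda$, $\lambda_1=\lambda_3=\kappa$, and
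\[
d_1=\frac{|k_2-k_3|}M,\qquad d_2=\frac{|k_1-k_3|}m=\frac{|k_2-k|}m,\qquad d_3=\frac{|k_1-k_2|}M=\frac{|k_3-k|}M .
\]
By \eqref{velocity} and \eqref{separated},
\[
|v_2-v_3|\gtrsim m^{-1/2}d_1,\qquad|v_1-v_3|\gtrsim m\kappa^{-3/2}d_2,\qquad|v_1-v_2|\gtrsim m^{-1/2}d_3 .
\]
The relevant part of $\mathscr C_i$ lies in a disc of radius $2r_i$, where $r_1=r_3=m$ and $r_2=\kappa$. We claim that
\begin{equation}\label{curvebound}
\int_{\mathscr C_i}d_j^{-\theta}\,d\ell\lesssim r_i\qquad\text{for }0\leq\theta<1,\quad\text{if }j\neq i\text{ or }i=j=1 .
\end{equation}
Indeed, in each of these cases the numerator of $d_j$ is a multiple of the distance from the moving point to a fixed point, namely $k_i$ or $(k_0+k_1)/2$. If the scales are not separated, or if $j=2$, the denominator is comparable to $r_i$ and \eqref{crofton} applies. In the remaining cases $d_j\sim1$.

Let $\theta_1=1-\eta/2$ and $\theta_2=\theta_3=1-\eta$. For $i\neq j$, we deduce from \eqref{coarea} and \eqref{curvebound} that
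\begin{equation}\label{halfbound}
\int f_i^2\,\frac{d_i^{\theta_i}}{d_j^{\theta_j}}\,d\sigma_k\lesssim\rho_i\,\lambda_i^{-\frac{15}2}\,\fb_{\lambda_i}(f;k)^2,\qquad\rho_1=\rho_3=m^{\frac32},\quad\rho_2=\frac{\kappa^{5/2}}m .
\end{equation}
For $i=2,3$, we used that $d_i^{-\eta}$ is constant on $\mathscr C_i$ and is $O((1+\lambda_i/|k_i-k|)^\eta)$. For $i=1$, we used $d_1^{-\eta/2}d_j^{\eta-1}\leq d_1^{\eta/2-1}+d_j^{\eta/2-1}$.

By the Cauchy--Schwarz inequality, \eqref{halfbound} and Lemma~\ref{lem:kernel},
\[
\int|f_ig_j|\,d\mu_k\lesssim m^4M^2(\rho_i\rho_j)^{\frac12}(\lambda_i\lambda_j)^{-\frac{15}4}\,\fb_{\lambda_i}(f;k)\,\fb_{\lambda_j}(g;k).
\]
For $(i,j)=(1,3)$, the prefactor is $m^{11/2}M^2\kappa^{-15/2}\leq(\lambda/\kappa)^2$. For $i=2$, it is $m^{1/2}M^{-7/4}\kappa^{5/4}\leq(m/M)^{1/2}$.
\end{proof}

Each $k$ belongs to a bounded number of annuli $A_\lambda$. Summing over $\kappa$, we obtain for $j=1,3$
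\begin{align}
\int|f_2g_j|\,d\mu_k&\lesssim\|f\|_X\|g\|_X,\label{potential}\\
\int|f_1f_3|\,\frac{|k_2-k_0|^2}{|k_0|^2}\,d\mu_k&\lesssim\|f\|_X^2,\label{variance}\\
\int|f_1f_3|\,d\mu_k&\lesssim\langle k\rangle^2\|f\|_Y^2 .\label{rate}
\end{align}
For \eqref{variance} we used $|k_2-k_0|\leq2\kappa$. For \eqref{rate} we used \eqref{bb} and $b_\kappa(f)\leq\kappa^{15/4}\|f\|_2$. In particular, $\|\cV_f\|_\infty\lesssim\|f\|_X^2$.

Note that $\|\langle k\rangle f\|_1\lesssim\|f\|_Y$. Among three distinct indices $i,j,l\in\{0,1,2,3\}$, two are partners. Fixing one of these two wave vectors, and using \eqref{klein} and \eqref{potential}, we get
\begin{equation}\label{L1}
\int|f_ig_jh_l|\,(1+|k_2-k_0|)\,d\mu\lesssim\|f\|_Y\|g\|_Y\|h\|_Y .
\end{equation}
Thus every term of $\cQ_fg$ is in $L^1$ for $f,g\in Y$. By \eqref{bil2}, restricting \eqref{L1} to $M/m>K$ gains a factor $K^{-1/2}$.

\subsection{The jump kernel at high frequency}

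For $f\in L^2$ supported in a compact annulus of $\R^2\setminus\{0\}$, let
\begin{gather*}
J_f^\infty(k,\xi)=(k\wedge\hat\xi)^2\,j_f(\xi),\\
j_f(\xi)=2\int|q|^4(1+c)^3f(q)f(q-\xi)\,\delta\big(\omega(q)-\omega(q-\xi)\big)\,dq,
\end{gather*}
where $c$ is the cosine of the angle between $q$ and $q-\xi$. In polar coordinates,
\begin{equation}\label{polar}
\int j_f\,\psi\,d\xi=4\int_0^\infty\!\!\iint_{S^1\times S^1}r^{\frac{13}2}(1+u\cdot u')^3f(ru)f(ru')\,\psi(ru-ru')\,du\,du'\,dr .
\end{equation}
So $j_f$ is even and integrable, and it depends continuously on $f\in L^2$. It is nonzero if $f\geq0$ is nonzero. The kernel $J_f^\infty$ is symmetric.

\begin{lemma}\label{lem:limit}
For such $f$, we have $|k|^{-2}\|J_f(k,\cdot)-J_f^\infty(k,\cdot)\|_1\to0$ as $|k|\to\infty$.
\end{lemma}

\begin{proof}
If $f,\tilde f$ are supported in a fixed annulus and $|k|$ is large, then \eqref{bil13} and \eqref{bb} give
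\begin{equation}\label{Jcontinuous}
|k|^{-2}\|J_f(k,\cdot)-J_{\tilde f}(k,\cdot)\|_1\lesssim\|f-\tilde f\|_2\,(\|f\|_2+\|\tilde f\|_2).
\end{equation}
We may therefore assume that $f$ is continuous. Both kernels then have bounded support in $\xi$, and they are $O(|k|^2/|\xi|)$ by \eqref{velocity} and \eqref{crofton}. By dominated convergence, it suffices to treat a fixed $\xi\neq0$.

As $|k|\to\infty$, the level $E=\omega(k+\xi)-\omega(k)$ tends to $0$. Hence, on the curve defining $J_f$,
\[
\xi\cdot(\hat k_1+\hat k_3)=(|k_1|-|k_3|)(1+c)\to0 .
\]
Since $|\hat k_1+\hat k_3|^2=2(1+c)$, formula \eqref{expansion} gives $|k|^{-2}\cT^2=2|k_1|^4(1+c)^3(\hat k\wedge\hat\xi)^2+o(1)$. Finally, $q\mapsto\omega(q)-\omega(q-\xi)$ is a submersion, so the integral of a compactly supported continuous function against $\delta(\omega(q)-\omega(q-\xi)-E)$ is continuous in $E$.
\end{proof}

\section{Local well-posedness at critical decay}\label{sec:lwp}

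We first study the linear equation
\begin{equation}\label{linear}
\partial_tg=\cQ_{f(t)}g,\qquad g(0)=g^{\ini},\qquad\text{with }f\in L^\infty(0,T;Y_+)\text{ given.}
\end{equation}

Let $\cZ$ be the space of functions such that $|k|^sg\in L^r$ for all $s\in\R$ and $1<r<\infty$. It is dense in $Y$ and in $Y\cap L^r_s$. By \eqref{rate}, Lemma~\ref{lem:partners} and Schur's test, $\cQ_f$ maps $\cZ$ continuously into itself, uniformly for $f$ bounded in $Y$.

\subsection{A priori estimates: weighted $L^r$ bounds}

\begin{lemma}\label{lem:linear}
For $g^{\ini}\in Y$, equation \eqref{linear} has a unique solution $g(t)=U_f(t)g^{\ini}$ in $L^\infty(0,T;Y)$. It belongs to $C([0,T];Y)$, and it is nonnegative if $g^{\ini}$ is. If $1<r<\infty$ and $W>0$ satisfies $|k||\nabla\log W|\leq A$, then
\begin{align}
\|Wg(t)\|_r&\leq\exp\Big(C_{A,r}\int_0^t\|f\|_X^2\,ds\Big)\|Wg^{\ini}\|_r,\label{weighted}\\
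\|g(t)\|_X&\leq C_0\exp\Big(C_0\int_0^t\|f\|_X^2\,ds\Big)\|g^{\ini}\|_X ,\label{Xbound}
\end{align}
where $C_0\geq1$ depends only on $p$.
\end{lemma}

\begin{proof}
\underline{The truncated equation.} Restrict $\mu$ to $M/m\leq K$, which preserves \eqref{klein}. By Lemma~\ref{lem:bilinear} and Schur's test, the resulting operator is bounded on each of the weighted spaces above. So the truncated equation has a solution $g^K$.

We estimate it by Davies' method, in the form used for jump processes in~\cite{CKS}. Write $g=g^K$ and $\psi=W^r|g|^{r-2}g$. On $\cR$, we have $|\log(W_2/W_0)|\lesssim|k_2-k_0|/|k_0|\lesssim1$. The product $(g_2-g_0)(\psi_2-\psi_0)$ can be negative only if $g_2/g_0$ lies between $1$ and $(W_0/W_2)^{r/(r-1)}$. In that case, each of the two factors has relative size $O(|k_2-k_0|/|k_0|)$. Thus, in all cases,
\[
-(g_2-g_0)(\psi_2-\psi_0)\lesssim\frac{|k_2-k_0|^2}{|k_0|^2}\,|W_0g_0|^r .
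\]
By \eqref{dirichlet}, \eqref{variance} and \eqref{potential}, we get $\frac d{dt}\|Wg\|_r^r\lesssim\|f\|_X^2\|Wg\|_r^r$. This is \eqref{weighted}, uniformly in $K$.

Now take $r=p$ and $W^\lambda=|k|^{\frac{19}4-\frac2p}\min(|k|/\lambda,\lambda/|k|)$, for which $A$ does not depend on $\lambda$. Since
\[
a_\lambda(g)\lesssim\|W^\lambda g\|_p\lesssim\sum_\kappa\frac mM\,a_\kappa(g),
\]
summing the squares gives \eqref{Xbound} for $g^K$.

\step{Removing the truncation.} Suppose that $g\in L^\infty(0,T;Y)$ solves $\partial_tg=\cQ_fg+E$ in $L^1$. By \eqref{L1}, we may apply \eqref{dirichlet} with $\psi=\pm\mathbf 1_{\pm g>0}$. We find
\[
\frac d{dt}\|g_\pm\|_1\leq C\|f\|_X^2\|g_\pm\|_1+\|E\|_1 .
\]
This proves uniqueness and positivity. Since $g^K$ is bounded in $Y$, it solves the full equation with $\|E\|_1=O(K^{-1/2})$. It therefore converges in $C([0,T];L^1)$. The bounds pass to the limit by Fatou's lemma, and the limit solves \eqref{linear} because each truncated operator is bounded on $L^1$.

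If $g^{\ini}\in\cZ$, then $g$ and $\partial_tg$ are bounded in $\cZ$. Continuity in time follows by density.
\end{proof}

\subsection{A priori estimates: coercivity}

For $\alpha\in\{0,\frac14\}$, let
\[
\langle g,w\rangle_\alpha=\int|k|^{\frac{15}2-2\alpha}gw\,dk,\qquad\|g\|_{H_\alpha}^2=\langle g,g\rangle_\alpha,\qquad\|g\|_{V_\alpha}^2=\|g\|_{H_\alpha}^2+\big[|k|^{\frac{19}4-\alpha}g\big]^2,
\]
and $\|E\|_{V_\alpha^*}=\sup\{\langle E,w\rangle_\alpha:w\in\cZ,\ \|w\|_{V_\alpha}\leq1\}$. We drop the index when $\alpha=0$. The case $\alpha=\frac14$ is needed only in Section~\ref{sec:blowup}.

We shall use two elementary facts. First, by Plancherel's theorem $[F]^2\sim\int\min(|\zeta|^2,1)|\widehat F(\zeta)|^2d\zeta$. Hence, for $F\in L^2$ and $r_0>0$,
\begin{equation}\label{plancherel}
\|F(\cdot+\xi)-F\|_2\lesssim\langle\xi\rangle[F],\qquad[F]^2\leq C_{r_0}\int_{|\xi|\leq r_0}\|F(\cdot+\xi)-F\|_2^2\,d\xi .
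\end{equation}
Second, if $|k_2|\sim|k_0|$ and $\beta\in\R$,
\begin{equation}\label{commute}
|k_2|^\beta F_2-|k_0|^\beta F_0=|k_0|^\beta\Big(F_2-F_0+O\Big(\frac{|k_2-k_0|}{|k_0|}|F_2|\Big)\Big).
\end{equation}

Call a set $\cK\subset Y_+$ \emph{nondegenerate} if it is bounded in $Y$ and there are $c,C>0$ such that
\begin{equation}\label{garding}
\langle\cQ_fg,g\rangle_\alpha\leq-c\|g\|_{V_\alpha}^2+C\|g\|_{H_\alpha}^2\qquad\text{for all }f\in\cK,\ g\in\cZ,\ \alpha\in\{0,\tfrac14\}.
\end{equation}
The next lemma plays the role of the coercivity estimate for the non-cutoff Boltzmann operator~\cite{ADVW}.

\begin{lemma}\label{lem:coercive}
For every $f^*\in Y_+\setminus\{0\}$, there is $\rho>0$ such that every $Y$-bounded subset of $\{f\in Y_+:\|f-f^*\|_H\leq\rho\}$ is nondegenerate. In particular, every compact subset of $Y_+\setminus\{0\}$ has a nondegenerate neighborhood in $Y_+$.
\end{lemma}

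\begin{proof}
Let $A$ be a compact annulus in $\R^2\setminus\{0\}$ with $f^*\mathbf 1_A\neq0$. Let $G=|k|^{\frac{19}4-\alpha}g$, and define
\[
P_k(x)=|k|^{-2}J_{f\mathbf 1_A}(k,x-k),\qquad D(k)=\int P_k(x)\,|G(x)-G(k)|^2\,dx .
\]
With $\psi=|k|^{\frac{11}4-\alpha}G$, formula \eqref{commute} gives
\[
(g_2-g_0)(\psi_2-\psi_0)\geq\frac{|G_2-G_0|^2}{2|k_0|^2}-C\,\frac{|k_2-k_0|^2}{|k_2|^2}\,\frac{G_2^2}{|k_2|^2}.
\]
By \eqref{dirichlet}, \eqref{klein}, \eqref{variance} and \eqref{potential}, and since $J_f\geq J_{f\mathbf 1_A}$,
\begin{equation}\label{dissipation}
\langle\cQ_fg,g\rangle_\alpha\leq-\frac14\int D(k)\,dk+C\|f\|_X^2\|g\|_{H_\alpha}^2 .
\end{equation}

We now show that the jump laws from two nearby points overlap. The functions $J^\infty_{f^*\mathbf 1_A}(u,\cdot)$, $u\in S^1$, form a compact subset of $L^1$, and their integrals are at least some $2c_*>0$. We use Lemma~\ref{lem:limit}, \eqref{Jcontinuous}, and the continuity of translations in $L^1$. They provide $\rho,r_0,\Lambda_0>0$ with the following property. If $\|f-f^*\|_H\leq\rho$, $|k|\geq\Lambda_0$ and $|k'-k|\leq r_0$, then $P_k$ and $P_{k'}$ are both within $c_*/2$ of $J^\infty_{f^*\mathbf 1_A}(\hat k,\cdot-k)$ in $L^1$. Consequently $\int\min(P_k,P_{k'})\,dx\geq c_*$.

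Integrating $|G(k)-G(k')|^2\leq2|G(x)-G(k)|^2+2|G(x)-G(k')|^2$ against this minimum gives
\[
c_*|G(k)-G(k')|^2\leq2D(k)+2D(k').
\]
We integrate over such $k,k'$. The region $|k|\leq\Lambda_0$ is controlled by $\|g\|_{H_\alpha}^2$. By \eqref{plancherel}, we obtain $[G]^2\lesssim\int D\,dk+\|g\|_{H_\alpha}^2$, and \eqref{dissipation} yields \eqref{garding}.
\end{proof}

Suppose that $f$ takes its values in a nondegenerate set, and that $w$ is Lipschitz in time with values in $\cZ$. Then \eqref{garding} and Gr\"onwall's lemma give, for $t\leq T$,
\begin{equation}\label{energy}
\|w(t)\|_{H_\alpha}^2+\int_0^t\|w\|_{V_\alpha}^2\,ds\lesssim\|w(0)\|_{H_\alpha}^2+\int_0^t\|\partial_tw-\cQ_fw\|_{V_\alpha^*}^2\,ds .
\end{equation}
The constant depends on the set and on an upper bound for $T$. By density, we obtain the gain of regularity
\begin{equation}\label{lineargain}
\int_0^T\|U_f(t)g^{\ini}\|_V^2\,dt\lesssim\|g^{\ini}\|_H^2,\qquad g^{\ini}\in Y .
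\end{equation}

\subsection{A priori estimates: differences}

The norm of $V$ controls every symmetric jump operator of the right size, however rough its kernel.

\begin{lemma}\label{lem:jump}
Let $J$ be a signed symmetric kernel, supported where $|\xi|\leq r$, $|k|\geq\rho$ and $|k+\xi|\leq16|k|$, with $r\geq1$. Assume that $\int|J(k,\xi)|\,d\xi\leq\epsilon|k|^2$ for all $k$. Then, for $g\in\cZ$,
\[
\Big\|\int J(k,\xi)\big(g(k+\xi)-g(k)\big)\,d\xi\Big\|_{V_\alpha^*}\lesssim\epsilon\,r^2\rho^{-\alpha}\|g\|_V .
\]
\end{lemma}

\begin{proof}
For $F\in L^2$, let
\[
\partial F(k,\xi)=|F(k+\xi)-F(k)|+\frac r{|k|}|F(k+\xi)|,\qquad S(k)=r^{-2}\int_{|\xi|\leq r}|F(k+\xi)-F(k)|^2d\xi .
\]
If $|\xi|\leq r$, the discs of radius $r$ around $k$ and $k+\xi$ overlap on a set of area at least $r^2$. Hence $|F(k+\xi)-F(k)|^2\leq2S(k)+2S(k+\xi)$. By \eqref{plancherel}, $\int S\,dk\lesssim r^2[F]^2$. The symmetry of $J$ then gives
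\[
\iint|J|\,|k|^{-2}(\partial F)^2\,d\xi\,dk\lesssim\epsilon r^2\Big([F]^2+\big\||k|^{-1}F\big\|_2^2\Big).
\]
Let $w\in\cZ$. We symmetrize as in \eqref{dirichlet} and use \eqref{commute}. The pairing with $w$ is then at most a constant times
\[
\iint|J|\,|k|^{-2-\alpha}\,\partial\big(|k|^{\frac{19}4}g\big)\,\partial\big(|k|^{\frac{19}4-\alpha}w\big)\,d\xi\,dk .
\]
The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\begin{lemma}\label{lem:difference}
For $f,\tilde f\in Y_+$ and $g\in\cZ$,
\[
\|(\cQ_f-\cQ_{\tilde f})g\|_{V_\alpha^*}\lesssim\|f-\tilde f\|_{H_\alpha}\,\|f+\tilde f\|_Y\,\big(\|g\|_V+\|g\|_X\big).
\]
\end{lemma}

\begin{proof}
Let $f^-=|f-\tilde f|$ and $f^+=f+\tilde f$, so that $|f_if_j-\tilde f_i\tilde f_j|\leq f^-_if^+_j+f^+_if^-_j$. We test against $w\in\cZ$.

\step{Jumps driven by long waves.} Fix $\kappa$, and consider the part of $\cL_f-\cL_{\tilde f}$ coming from all $\lambda\geq2^7\kappa$. By \eqref{bil13} and \eqref{bb}, Lemma~\ref{lem:jump} applies with
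\[
\epsilon\sim\kappa^{-2}b_\kappa(f^-)b_\kappa(f^+),\qquad r\sim\langle\kappa\rangle,\qquad\rho\sim\kappa .
\]
The sum over $\kappa$ is acceptable, because
\[
\sum_\kappa\kappa^{-\alpha}b_\kappa(f^-)\,(1+\kappa^{-2})\,b_\kappa(f^+)\lesssim\|f^-\|_{H_\alpha}\|f^+\|_Y .
\]

No cancellation is needed in the other terms. We claim that the contribution of $\cR_{\lambda,\kappa}$ to each of them is at most a constant times
\begin{equation}\label{piece}
\Big(\frac mM\Big)^{1/2}\lambda^{-2\alpha}\,b_\lambda(w)\,a_\lambda(g)\,\big(b_\lambda(f^-)+b_\kappa(f^-)\big)\,\|f^+\|_X .
\end{equation}
This suffices. Indeed $\lambda^{-\alpha}(b_\lambda(f^-)+b_\kappa(f^-))\lesssim(M/m)^{1/4}\|f^-\|_{H_\alpha}$, so we can sum in $\kappa$, and then in $\lambda$ by Cauchy--Schwarz.

\step{Terms containing $g_0$.} These are the terms of $\cV$, and the loss term of $\cL$ for $\lambda<2^7\kappa$. They are bounded by
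\[
\lambda^{\frac{15}2-2\alpha}\int_{\cR_{\lambda,\kappa}}|w_0g_0|\,f^-_if^+_j\,d\mu .
\]
By Lemma~\ref{lem:bilinear}, the integral of $f^-_if^+_j$ against $\mu_k$ is $O\big((m/M)^{1/2}\fb_{\lambda_i}(f^-;k)\|f^+\|_X\big)$, with $\lambda_i\in\{\lambda,\kappa\}$. Cauchy--Schwarz in $k$ and \eqref{bbaverage} give \eqref{piece}.

\step{Terms containing $g_2$.} Here $\lambda<2^7\kappa$ and $\{i,j\}=\{1,3\}$. On $\cR_{\lambda,\kappa}$,
\[
\int|w_0g_2|\,f^-_if^+_j\,d\mu\leq\Big(\int w_0^2\,|g_2|f^+_j\,d\mu\Big)^{1/2}\Big(\int(f^-_i)^2\,|g_2|f^+_j\,d\mu\Big)^{1/2}.
\]
In the first integral we fix $k_0$, whose partner is $k_2$. In the second we fix $k_i$, whose partner is $k_j$. By \eqref{klein}, estimate \eqref{bil2} applies to both. The product is thus at most a constant times
\[
(m/M)^{1/2}\,a_\lambda(g)\,a_\kappa(f^+)\,\|w\|_{L^2(A_\lambda)}\|f^-\|_{L^2(A_\kappa)} .
\]
Multiplying by $\lambda^{\frac{15}2-2\alpha}$ and using $\lambda\lesssim\kappa$ gives \eqref{piece}.
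\end{proof}

Now let $f,\tilde f$ take their values in a nondegenerate set, and let $\tilde g=U_{\tilde f}g^{\ini}$. By \eqref{energy} and Lemma~\ref{lem:difference},
\begin{equation}\label{stability}
\|(U_f(t)-U_{\tilde f}(t))g^{\ini}\|_{H_\alpha}^2\lesssim\int_0^t\|f-\tilde f\|_{H_\alpha}^2\big(\|\tilde g\|_V^2+\|\tilde g\|_X^2\big)\,ds .
\end{equation}
This holds first for $g^{\ini}\in\cZ$. It extends to $g^{\ini}\in Y$ by Lemma~\ref{lem:linear} and \eqref{lineargain}.

\begin{lemma}\label{lem:strong}
Let $f^j$ and $f$ take their values in a common nondegenerate set, and let $f^j\to f$ in $L^\infty(0,T;H_\alpha)$. Then $U_{f^j}g^{\ini}\to U_fg^{\ini}$ in $C([0,T];Y)$ for every $g^{\ini}\in Y$. The same holds in $Y\cap L^r_s$.
\end{lemma}

\begin{proof}
The propagators are uniformly bounded on these spaces, so we may assume that $g^{\ini}\in\cZ$. The solutions are then bounded in $\cZ$, and they converge in $H_\alpha$ by \eqref{stability}. By H\"older's inequality, they converge in every norm of $\cZ$.
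\end{proof}

\subsection{Proof of Theorem~\ref{thm:lwp}}

\noindent\underline{Conservation laws.} Any solution satisfies $n=U_nn^{\ini}$, so it is continuous with values in $Y$. For bounded $\psi$, \eqref{L1} and \eqref{klein} give
\[
\frac d{dt}\int\psi n\,dk=\frac14\int\big[n_1n_3(n_2-n_0)+n_0n_2(n_3-n_1)\big](\psi_0+\psi_1-\psi_2-\psi_3)\,d\mu .
\]
Take for $\psi$ the truncation at height $R$ of $1$, of $\omega$, or of a component of $k$. The last factor is then $O(1+|k_2-k_0|)$ uniformly in $R$, and it tends to zero as $R\to\infty$. The conservation laws follow from \eqref{L1} and dominated convergence. In particular, a solution is either identically zero or never zero.

\step{Uniqueness and stability.} By Lemma~\ref{lem:coercive}, the orbit of a nonzero solution on $[0,T]$ has a nondegenerate neighborhood. So (iv) follows from \eqref{lineargain}. For two nonzero solutions, write
\[
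n-\tilde n=U_n(n^{\ini}-\tilde n^{\ini})+(U_n-U_{\tilde n})\tilde n^{\ini}.
\]
By \eqref{weighted}, \eqref{stability}, \eqref{lineargain} and Gr\"onwall's lemma,
\begin{equation}\label{lipschitz}
\sup_{t\leq T}\|n(t)-\tilde n(t)\|_{H_\alpha}\lesssim\|n^{\ini}-\tilde n^{\ini}\|_{H_\alpha}.
\end{equation}
The constant depends only on $T$ and on a nondegenerate set containing both orbits. This proves uniqueness.

\step{Existence.} Fix $f^*\in Y_+\setminus\{0\}$, take $\rho$ from Lemma~\ref{lem:coercive}, and let
\[
\cK=\big\{f\in Y_+:\ \|f\|_Y\leq2C_0(\|f^*\|_Y+1),\ \ \|f-f^*\|_H\leq\rho\big\}.
\]
This set is nondegenerate, and it is closed in $H$ by Fatou's lemma. Let $0<\epsilon<1$, let $n^{\ini}\in Y_+$ satisfy $\|n^{\ini}-f^*\|_Y\leq\epsilon$, and choose $g^*\in\cZ$ with $\|g^*-f^*\|_Y\leq\epsilon$.

Let $f:[0,T]\to\cK$ be continuous in $H$, and let $g=U_fn^{\ini}$. For small $T$, Lemma~\ref{lem:linear} gives $\|g\|_Y\leq2C_0(\|f^*\|_Y+1)$. Splitting $g=U_fg^*+U_f(n^{\ini}-g^*)$ and using \eqref{lineargain}, we also get
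\[
\sup_{t\leq T}\|g(t)-f^*\|_H\lesssim\epsilon+C_\epsilon T,\qquad\int_0^T\big(\|g\|_V^2+\|g\|_X^2\big)\,dt\lesssim\epsilon^2+C_\epsilon T .
\]
Choose $\epsilon$, and then $T$, small. By \eqref{stability}, $f\mapsto U_fn^{\ini}$ is a contraction of $C([0,T];\cK)$ for the norm of $H$. Its fixed point is a solution. By \eqref{lipschitz} and Lemma~\ref{lem:strong}, this solution depends continuously on $n^{\ini}$ in $Y$, and in $Y\cap L^r_s$.

The time $T$ is uniform near $f^*$. Covering a compact orbit by finitely many such neighborhoods and iterating, we obtain (iii) for $n^{\ini}\neq0$.

\step{The lifespan.} Suppose that $T^*<\infty$ and that $\|n\|_X$ is bounded on $[0,T^*)$. By Lemma~\ref{lem:linear}, $n$ is bounded in $Y$ and extends continuously to $T^*$. It can then be continued, which is a contradiction. On the other hand, \eqref{Xbound} and a continuity argument give $\|n(t)\|_X\leq2C_0\|n^{\ini}\|_X$ as long as $t\leq c\|n^{\ini}\|_X^{-2}$. This proves the lower bound on $T^*$, and applying it at time $t$ gives the blow-up rate. The same bounds and \eqref{weighted} give (iii) for $n^{\ini}=0$. \qed

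\section{Blow-up near an arbitrary spectrum}\label{sec:blowup}

\subsection{The diffusion felt by short waves}

For $u,u'\in S^1$, define the matrix $N=N_{u,u'}$ by
\[
Nk=(1+u\cdot u')\,\big(k\cdot(u+u')\big)\,(u-u').
\]
It is nilpotent, since $u+u'\perp u-u'$. For $f\in H$, let
\[
d\nu_f=\Big(\int_0^\infty r^{\frac{17}2}f(ru)f(ru')\,dr\Big)du\,du',\qquad\cD_fh=\int(Nk\cdot\nabla)^2h\,d\nu_f .
\]
The measure $\nu_f$ has mass at most $2\pi\|f\|_H^2$. Note that $(Nk\cdot\nabla)^2h=\nabla^2h(Nk,Nk)$, and that $\cD_f$ commutes with $R_\Lambda$. If $f$ is supported in an annulus, \eqref{polar} shows that
\begin{equation}\label{secondmoment}
\cD_fh(k)=\frac12\int J_f^\infty(k,\xi)\,\nabla^2h(k)(\xi,\xi)\,d\xi .
\end{equation}

Thus $\cD_f$ is a superposition of random shears, as in Kraichnan's model of a passive scalar~\cite{Kra}. We solve the associated equation accordingly. Fix $n\in C([0,T];Y_+\setminus\{0\})$. The tensor $\int N\otimes N\,d\nu_{n(t)}$ is symmetric and nonnegative on the space of traceless matrices. Taking its square root, we write it as $\sum_{i=1}^3B_i(t)\otimes B_i(t)$, with $B_i$ traceless and continuous. Let $\Phi_t$ solve the It\^o equation
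\[
d\Phi_t=\sqrt2\,\sum_i\Phi_tB_i(t)\,d\beta_i(t),\qquad\Phi_0=I,
\]
where the $\beta_i$ are independent Brownian motions. All moments of $\Phi_t$ are bounded on $[0,T]$, and $\E\Phi_t=I$. Since $\sum\det B_i=\int\det N\,d\nu_n=0$, It\^o's formula gives $\det\Phi_t=1$. It also shows that, for $h^{\ini}\in C_c^\infty(\R^2)$,
\begin{equation}\label{defh}
h(t,k)=\E\,h^{\ini}(\Phi_tk)\qquad\text{solves}\qquad\partial_th=\cD_{n(t)}h .
\end{equation}
The function $h(t)$ is Schwartz. If $h^{\ini}$ vanishes near the origin, then $h(t)$ vanishes there to infinite order, because $\|\Phi_t^{-1}\|=\|\Phi_t\|$. All these bounds are uniform on $[0,T]$.

\begin{lemma}\label{lem:diffusion}
Let $h^{\ini}\in C_c^\infty(\R^2\setminus\{0\})$. As $\Lambda\to\infty$ and $f\to n$ in $C([0,T];Y_+)$, jointly,
\[
\sup_{t\leq T}\|U_f(t)R_\Lambda h^{\ini}-R_\Lambda h(t)\|_H\to0 .
\]
\end{lemma}

\begin{proof}
For $F\in Y_+$, let $e_\Lambda(F,h)=\|\cQ_FR_\Lambda h-R_\Lambda\cD_Fh\|_{V^*}$, and set
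\[
\|h\|_*=\|h\|_X+\sum_{j=0}^2\big\||k|^j\nabla^jh\big\|_H .
\]
Since $[G]\lesssim\|\nabla G\|_2$, we have $\|R_\Lambda h\|_V+\|R_\Lambda h\|_X\lesssim\|h\|_*$ uniformly in $\Lambda$. By Lemma~\ref{lem:difference}, $e_\Lambda$ is Lipschitz on bounded sets for the norms $\|F\|_Y$ and $\|h\|_*$, again uniformly in $\Lambda$. Applying \eqref{energy} to the difference in the statement, we are reduced to proving that $\int_0^Te_\Lambda(n(t),h(t))^2\,dt\to0$.

By dominated convergence and density, it suffices to show that $e_\Lambda(F,h)\to0$ for fixed $F,h\in C_c^\infty(\R^2\setminus\{0\})$ with $F\geq0$. For large $\Lambda$, we have $\cV_FR_\Lambda h=0$, and only bounded jumps from points $|k|\sim\Lambda$ contribute to $\cL_FR_\Lambda h$. By Lemmas~\ref{lem:limit} and~\ref{lem:jump}, replacing $J_F$ by $J_F^\infty$ produces an error which tends to zero in $V^*$. Since $J_F^\infty$ is even in $\xi$, Taylor's formula and \eqref{secondmoment} give
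\[
\Big\|\int J_F^\infty(k,\xi)\big(R_\Lambda h(k+\xi)-R_\Lambda h(k)\big)\,d\xi-R_\Lambda\cD_Fh\Big\|_H=O(\Lambda^{-1}).\qedhere
\]
\end{proof}

\subsection{Amplification of a packet}

The diffusion $\cD_n$ depends on time and can be very anisotropic. We need a measure of its strength which both forces a packet to grow and is produced by the grown packet. For $f\geq0$, define
\begin{gather*}
\Gamma[f]=\int_0^\infty\!\!\iint_{S^1\times S^1}r^{\frac{17}2}f(ru)\min\big(f(ru'),f(-ru')\big)\,|u\wedge u'|^4\,du\,du'\,dr,\\
\tau_n(t)=\int_0^t\Gamma[n(s)]\,ds .
\end{gather*}
The functional $\Gamma$ is invariant under $R_\Lambda$, homogeneous of degree $2$, and Lipschitz on bounded subsets of $H$. It is also superadditive: $\Gamma[f+g]\geq\Gamma[f]+\Gamma[g]$ for $f,g\geq0$.

\begin{lemma}\label{lem:growth}
We have $\E\|\Phi_t\|^{-2}\lesssim e^{-\tau_n(t)/4}$, with an absolute constant.
\end{lemma}

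\begin{proof}
Let $h$ be a Schwartz function, let $(x_1,x_2)$ be orthonormal coordinates, and let $a>0$. From $\sup_{x_1}h^2\leq\int|h\,\partial_1h|\,dx_1$ we get
\[
\int_{|x_1|\leq a|x_2|}h^2\,dx\leq2a\,\|h\|_2\,\|x_2\partial_1h\|_2 .
\]
Adding the analogous bound on the complement and optimizing in $a$,
\[
\|h\|_2^2\leq16\,\|x_1\partial_2h\|_2\,\|x_2\partial_1h\|_2 .
\]
Take the axes along $u+u'$ and $u-u'$. Then
\begin{align*}
N_{u,u'}k\cdot\nabla&=2(1+u\cdot u')\,|u\wedge u'|\,x_1\partial_2,\\
N_{u,-u'}k\cdot\nabla&=2(1-u\cdot u')\,|u\wedge u'|\,x_2\partial_1 .
\end{align*}
Therefore
\[
\|N_{u,u'}k\cdot\nabla h\|_2^2+\|N_{u,-u'}k\cdot\nabla h\|_2^2\geq\tfrac12|u\wedge u'|^4\|h\|_2^2 .
\]
We bound $n(ru')$ from below by $\min(n(ru'),n(-ru'))$ and symmetrize in $u'\mapsto-u'$. Since the fields $Nk$ are divergence free, this gives
\[
-\int h\,\cD_nh\,dk=\int\|Nk\cdot\nabla h\|_2^2\,d\nu_n\geq\tfrac14\Gamma[n]\,\|h\|_2^2 .
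\]
Hence the function \eqref{defh} satisfies $\|h(t)\|_2\leq e^{-\tau_n(t)/4}\|h^{\ini}\|_2$. Now choose $h^{\ini}\geq\mathbf 1_{|k|\leq1}$. Since $\|\Phi_t\|\geq1$,
\[
\pi\,\E\|\Phi_t\|^{-2}\leq\int_{|k|\leq1}h(t,k)\,dk\lesssim e^{-\tau_n(t)/4}.\qedhere
\]
\end{proof}

Fix $\chi\in C_c^\infty(\R;[0,1])$ equal to $1$ on $[-2,2]$. For $L\geq1$, our packets are
\[
\varphi_L(k)=c_*L^{-\frac12}\chi\big(L^{-1}\log|k|\big)\,|k|^{-\frac{19}4},
\]
where $c_*\in(0,1]$ is chosen so that $\|\varphi_L\|_X\leq1$ for all $L$.

\begin{lemma}\label{lem:packet}
There is $c_1>0$, depending only on $p$, with the following property. For $L$ large enough, depending on $n$ and $T$, the function \eqref{defh} with $h^{\ini}=\varphi_L$ satisfies
\[
\Gamma[h(t)]\geq3c_1e^{\tau_n(t)/8},\qquad0\leq t\leq T .
\]
\end{lemma}

\begin{proof}
Let $\phi(u)=\E|\Phi_tu|^{-19/4}$ for $u\in S^1$. This function is even, and $\phi\geq(\E\|\Phi_t\|)^{-19/4}$ by Jensen's inequality. The event $\|\Phi_t\|>e^L$ contributes at most $e^{-L}\E\|\Phi_t\|^6$ to $\phi$. So, for $L$ large, $t\leq T$ and $|\log|k||\leq L$,
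\[
h(t,k)\geq\tfrac12c_*L^{-\frac12}|k|^{-\frac{19}4}\phi(\hat k).
\]
It follows that
\begin{equation}\label{angular}
\Gamma[h(t)]\geq\frac{c_*^2}2\iint\phi(u)\phi(u')\,|u\wedge u'|^4\,du\,du' .
\end{equation}

If $F\geq0$ is homogeneous of degree $-2$, then $\int_{S^1}F\,du$ is twice the area of $\{F\geq1\}$. This integral is therefore invariant under $SL_2(\R)$. We apply this to $F(k)=|k|^{-19/4}|k\wedge\Phi_tu'|^{11/4}$. With an absolute constant $c_0>0$,
\[
\int\phi(u)\,|u\wedge u'|^{\frac{11}4}\,du=c_0\,\E|\Phi_tu'|^{\frac{11}4}.
\]
This identity has two consequences. First, the right-hand side is at least $c_0$, because $\E\Phi_t=I$. Writing $I_\phi=\int\phi\,du$, H\"older's inequality then gives
\[
\int\phi(u)\,|u\wedge u'|^4\,du\geq c_0^{16/11}I_\phi^{-5/11}\qquad\text{for every }u'\in S^1 .
\]
Second, integrating the identity in $u'$ and using Jensen's inequality and Lemma~\ref{lem:growth},
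\[
I_\phi\gtrsim\E\|\Phi_t\|^{\frac{11}4}\geq\big(\E\|\Phi_t\|^{-2}\big)^{-\frac{11}8}\gtrsim e^{11\tau_n(t)/32}.
\]
By \eqref{angular}, $\Gamma[h(t)]\gtrsim I_\phi^{6/11}\gtrsim e^{3\tau_n(t)/16}$, which is enough.
\end{proof}

We transfer this to the nonlinear equation.

\begin{lemma}\label{lem:step}
Let $f^*\in Y_+\setminus\{0\}$ with $T^*(f^*)>T$. There are $L\geq1$ and $\epsilon_*>0$ with the following property. Let $n^{\ini}\in Y_+$ satisfy $\|n^{\ini}-f^*\|_Y\leq\epsilon_*$, and let $0<\epsilon\leq\epsilon_*$. Then, for all sufficiently large $\Lambda$, the solutions $n$ and $\tilde n$ with data $n^{\ini}$ and $n^{\ini}+\epsilon R_\Lambda\varphi_L$ have lifespan larger than $T$, and
\[
\Gamma[\tilde n(t)]\geq\Gamma[n(t)]+2c_1\epsilon^2e^{\tau_n(t)/8},\qquad0\leq t\leq T .
\]
\end{lemma}

\begin{proof}
Let $n^*$ be the solution with datum $f^*$, and take $L$ from Lemma~\ref{lem:packet} applied to $n^*$. For large $\Lambda$, we have $\|R_\Lambda\varphi_L\|_Y\leq2$. By Theorem~\ref{thm:lwp}(iii), if $\epsilon_*$ is small, then $n$ and $\tilde n$ exist beyond $T$ and are as close to $n^*$ in $C([0,T];Y)$ as we wish. In particular, they stay in a fixed nondegenerate set. By Lemmas~\ref{lem:diffusion} and~\ref{lem:packet}, for $\epsilon_*$ small and $\Lambda$ large,
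\[
\Gamma\big[U_{\tilde n}(t)R_\Lambda\varphi_L\big]\geq\tfrac52c_1e^{\tau_n(t)/8},\qquad0\leq t\leq T .
\]

Now fix $n^{\ini}$ and $\epsilon$, and let $\Lambda\to\infty$. Since $\|R_\Lambda\varphi_L\|_{H_{1/4}}=O(\Lambda^{-1/4})$, estimate \eqref{lipschitz} shows that $\tilde n\to n$ in $L^\infty(0,T;H_{1/4})$. By Lemma~\ref{lem:strong}, $U_{\tilde n}n^{\ini}\to n$ in $C([0,T];Y)$. Hence $\Gamma[U_{\tilde n}(t)n^{\ini}]\to\Gamma[n(t)]$, uniformly in $t$. Finally,
\[
\tilde n=U_{\tilde n}n^{\ini}+\epsilon\,U_{\tilde n}R_\Lambda\varphi_L
\]
is a sum of two nonnegative functions, and $\Gamma$ is superadditive.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:blowup}}

If $T^*(n^{\ini})\leq T$, we take $z=0$. Otherwise, let $y_*=16/(c_1T)$ and
\[
\gamma(t,y)=\frac{c_1y}{1-c_1ty/16},\qquad0\leq t\leq T,\quad0\leq y<y_* .
\]
This function solves the Liouville equation in the form
\begin{equation}\label{liouville}
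\partial_y\gamma(t,y)=c_1\exp\Big(\frac18\int_0^t\gamma(s,y)\,ds\Big),
\end{equation}
and $\gamma(T,y)\to\infty$ as $y\to y_*$.

\step{Admissible sums.} Consider a finite sum $z=\sum_i\epsilon_iR_{\Lambda_i}\varphi_{L_i}$, and put $y=\sum_i\epsilon_i^2$. We call it \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item[(A1)] $0<\epsilon_i\leq\delta$, all the packets are supported in $\{|k|\geq1/\delta\}$, and no annulus $A_\lambda$ meets the supports of two of them.
\item[(A2)] $y<y_*$ and $T^*(n^{\ini}+z)>T$.
\item[(A3)] The solution $n$ with datum $n^{\ini}+z$ satisfies $\Gamma[n(t)]\geq\gamma(t,y)$ on $[0,T]$.
\end{enumerate}
The empty sum is admissible. By (A1), $\|z\|_X^2\leq y$.

An admissible sum can always be extended by one more packet. Indeed, for small $\epsilon$ we have $y+\epsilon^2<y_*$ and
\begin{equation}\label{euler}
\gamma(t,y+\epsilon^2)\leq\gamma(t,y)+2\epsilon^2\partial_y\gamma(t,y),\qquad0\leq t\leq T .
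\end{equation}
By (A3) and \eqref{liouville}, $\partial_y\gamma(t,y)\leq c_1e^{\tau_n(t)/8}$. So Lemma~\ref{lem:step}, with $f^*=n^{\ini}+z$ and $\Lambda$ large, provides an admissible extension.

\step{The construction.} We define admissible sums $z_j$ by induction, starting from $z_0=0$. Given $z_j$, we add a packet whose amplitude $\epsilon_{j+1}$ is at least half the supremum of the amplitudes for which an admissible extension exists.

Since $\sum\epsilon_j^2\leq y_*$, the amplitudes tend to zero. By (A1), $z_j$ converges in $Y$ to a function $z$ with $\|z\|_X^2\leq16/(c_1T)$. The sum is locally finite and its terms have disjoint supports. Hence $z$ is smooth and radial, and $0\leq z\leq\delta|k|^{-19/4}\mathbf 1_{|k|\geq1/\delta}$.

\step{The limit blows up.} Suppose that $T^*(n^{\ini}+z)>T$. By Theorem~\ref{thm:lwp}(iii), the solutions with data $n^{\ini}+z_j$ converge in $C([0,T];Y)$. By (A3), $\gamma(T,y_j)$ is bounded, so $\sup_jy_j<y_*$. Therefore \eqref{euler} holds at all the points $y_j$, for all sufficiently small $\epsilon$ independent of $j$.

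Apply Lemma~\ref{lem:step} with $f^*=n^{\ini}+z$. We obtain a fixed $\epsilon>0$ such that, for every large $j$, the sum $z_j$ has an admissible extension of amplitude $\epsilon$. Then $\epsilon_{j+1}\geq\epsilon/2$ for all large $j$, which contradicts $\epsilon_j\to0$. \qed

\subsection{Proof of Corollary~\ref{cor:main}}

For the function $z$ of Theorem~\ref{thm:blowup}, we have $\|z\|_Y\lesssim\|z\|_X\lesssim T^{-1/2}$. Taking $T$ large gives the density statement. Part (i) follows from Theorem~\ref{thm:lwp}, because $L^p_s\subset Y$ if $s+2/p>19/4$.

For (ii), it suffices to approximate a nonzero, nonnegative $n^{\ini}\in C_c^\infty(\R^2)$. The function $z$ is supported in $\{|k|\geq1\}$ and satisfies $a_\lambda(z)\lesssim\delta$. If $s+2/p\leq19/4$, this gives
\[
\|z\|_{L^p_s}^p\lesssim\sum_\lambda a_\lambda(z)^p\lesssim\delta^{p-2}\,T^{-1},
\]
which tends to zero with $\delta$. \qed

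\end{document}
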